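\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\G}{\mathcal{G}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Global stability of stratified shear flows]{On global stability of stratified shear flows for the inviscid Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

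\begin{abstract}
We consider the inviscid 2D Boussinesq equations on $\T\times\R$ near monotone shear flows whose Richardson number exceeds $\frac14$. These flows need not be close to Couette flow. We show that perturbations which are small with respect to a Gevrey weight $\exp(|\xi|^\sigma)$, $\sigma>\frac34$, lead to global solutions. They undergo inviscid damping and converge to a nearby shear flow, although their vorticity may grow like $\sqrt t$ for all times. For $\frac12<\sigma\le\frac34$, perturbations of size $\epsilon$ are stable almost up to the time $\epsilon^{-2/(3-4\sigma)}$. Both the exponent $\frac34$ and this time scale are optimal for the linearized problem around traveling waves, which exhibits norm inflation by $\exp(c\epsilon|\xi|^{3/4})$.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

This article is concerned with the long time behavior of the inviscid Boussinesq equations
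\begin{align}
\label{eq:B}
\begin{split}
\dt u+u\cdot\nabla u+\nabla p&=\theta e_2,\\
\dt\theta+u\cdot\nabla\theta&=0,\\
\di u&=0,\qquad (x,y)\in\T\times\R,
\end{split}
\end{align}
close to the stationary solutions
\begin{align}
\label{eq:steady}
u=(U(y),0),\qquad \theta=\Theta(y).
\end{align}

By the theorem of Miles and Howard \cite{Mil61,How61} such a flow has no growing modes if the local Richardson number $\Theta'/(U')^2$ exceeds $\frac14$ everywhere. The linearized dynamics have been described for Couette flow $U=y$, $\Theta=\alpha y$ \cite{Har75,YL18}, for nearby flows \cite{BCD22} and in bounded channels \cite{CN25,EN25}. In the Miles--Howard regime, mixing damps the velocity and the temperature at the rate $t^{-1/2}$, while the vorticity grows like $t^{1/2}$.

This growth separates the nonlinear problem from the Euler equations, where asymptotic stability in Gevrey classes is known \cite{BM15,IJ23,MZ24}, and from the viscous problem \cite{MSZ22}. A perturbation of size $\epsilon$ overturns the stratification at a time $t\approx\epsilon^{-2}$. Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCD23} proved that Gevrey perturbations of Couette flow follow the linear dynamics up to a small multiple of this time. They expected that a secondary instability then leads to a fully nonlinear regime. Zillinger \cite{Zil22} studied the linearization around traveling waves on the same time scale and asked what happens later for more regular data. His toy model points to the Gevrey class $\frac32$, but is not justified beyond $\epsilon^{-2}$. The published nonlinear stability results that we know of all stop at this time scale, and concern Couette flow or a fluid at rest \cite{JW24}.

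We have two aims:
\begin{itemize}
\item We show that the Miles--Howard condition implies \emph{global nonlinear} asymptotic stability of monotone shear flows in Gevrey classes below $\frac43$.
\item We show that the secondary instability does exist, and that its strength accounts for exactly this class.
\end{itemize}

For $0<\sigma<1$ and $\lambda>0$ we write
\begin{align*}
\|f\|_{\G^{\sigma,\lambda}}=\|e^{\lambda|\kk|^\sigma}\hat f\|_{L^2},\qquad \kk=(k,\xi)\in\Z\times\R,\qquad \G^\sigma=\bigcup_{\lambda>0}\G^{\sigma,\lambda}.
\end{align*}
The average in $x$ is denoted by $\av f$, and $f_{\neq}=f-\av f$.

\begin{defi}
We call \eqref{eq:steady} a \emph{Miles--Howard flow of class $\sigma$} if $U'-1\in\G^\sigma$, $\Theta'-\alpha\in\G^\sigma$ for some constant $\alpha$, and
\begin{align*}
\inf U'>0,\qquad \inf\frac{\Theta'}{(U')^2}>\frac14 .
\end{align*}
\end{defi}

No smallness is required here. For instance, one may take $U=y+A\tanh y$ and $\Theta=\alpha y$ with any $A\ge0$ and $\alpha>(1+A)^2/4$. We consider divergence-free initial data and set
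\begin{align*}
\epsilon=\|u(0)-(U,0)\|_{\G^{\sigma,\lambda_0}}+\|\theta(0)-\Theta\|_{\G^{\sigma,\lambda_0}}.
\end{align*}

\begin{theorem}[Global stability]
\label{thm:global}
Let $\frac34<\sigma<1$, $\lambda_0>0$, and let $(U,\Theta)$ be a Miles--Howard flow of class $\sigma$. There exist $\epsilon_0,C>0$ such that for $\epsilon\le\epsilon_0$ the solution of \eqref{eq:B} is global and smooth, and its velocity, temperature and vorticity $\omega$ satisfy
\begin{align}
\label{eq:damping}
\begin{split}
\|u^x_{\neq}\|_{L^2}+\|\theta_{\neq}\|_{L^2}+(1+t)\|u^y\|_{L^2}&\le C\epsilon(1+t)^{-1/2},\\
\|\omega_{\neq}\|_{L^2}&\le C\epsilon(1+t)^{1/2},\\
\|\av{u^x}-U\|_{H^2}+\|\av\theta-\Theta\|_{H^2}&\le C\epsilon .
\end{split}
\end{align}
There are profiles $U_\infty(y),\Theta_\infty(y)$ with
\begin{align}
\label{eq:mean}
\|\av{u^x}-U_\infty\|_{H^2}+\|\av\theta-\Theta_\infty\|_{H^2}\le C\epsilon^2(1+t)^{-3/4}.
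\end{align}
Let $\nu=(\Theta_\infty'/(U_\infty')^2-\frac14)^{1/2}$ and $\Phi=\int_0^t\av{u^x}d\tau$. There is a complex-valued $\Omega_\infty\in L^2$ such that for $t\ge1$
\begin{align}
\label{eq:scatter}
\big\|t^{-1/2}\omega_{\neq}(t,x+\Phi(t,y),y)-\re\big(t^{i\nu(y)}\Omega_\infty(x,y)\big)\big\|_{L^2}\le C\epsilon t^{-1/4}.
\end{align}
If $\lambda_0$ is small enough, there are arbitrarily small data with $\Omega_\infty\ne0$.
\end{theorem}

\begin{theorem}[Long time stability for rougher data]
\label{thm:long}
Let $\frac12<s_0<\sigma\le\frac34$, $\lambda_0>0$, and let $(U,\Theta)$ be a Miles--Howard flow of class $\sigma$. There exist $\epsilon_0,c,C>0$ such that for $\epsilon\le\epsilon_0$ the solution is smooth and satisfies \eqref{eq:damping} for
\begin{align*}
0\le t\le c\,\epsilon^{-2/(3-4s_0)}.
\end{align*}
\end{theorem}

To discuss optimality we recall the traveling waves near Couette flow, see \cite{Zil22} for $V=\sin$. If $V$ is a periodic function with mean zero and
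\begin{align*}
\dot f=g,\qquad \dot g=-\frac{\alpha f}{1+t^2},\qquad f(0)=\epsilon,\quad g(0)=0,
\end{align*}
then
\begin{align}
\label{eq:wave}
\omega=-1+f(t)V'(x-ty),\qquad\theta=\alpha y+g(t)V(x-ty)
\end{align}
is an exact solution of \eqref{eq:B}.

\begin{theorem}[Norm inflation around traveling waves]
\label{thm:inflation}
Let $\alpha>\frac14$. There exist a real trigonometric polynomial $V$ with mean zero and $c,C>0$ with the following property. For all $\frac12\le\sigma\le\frac34$, $0<\epsilon\le1$ and $T\ge C\epsilon^{-2}$, the linearization of \eqref{eq:B} around \eqref{eq:wave} has a solution with vertical frequencies $|\xi|\approx T^2$, whose initial velocity and temperature have norm at most $1$ in $\G^{\sigma,1}$, and whose vorticity $\Omega$ satisfies
\begin{align*}
\sup_{0\le t\le CT}\|\Omega(t)\|_{L^2}\ge\exp\big(c\epsilon T^{3/2}-CT^{2\sigma}\big).
\end{align*}
\end{theorem}

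Some remarks are in order.
\begin{itemize}
\item Compared with \cite{BBCD23}, Theorem \ref{thm:global} removes both the time restriction and the restriction to Couette flow. Theorem \ref{thm:long} improves the exponent in the time scale $\epsilon^{-2}$ for every $\sigma>\frac12$. No spectral assumption is needed beyond the Miles--Howard condition.
\item If $\Omega_\infty\neq0$, the vorticity is unbounded in time, so the solution does not stay close to \eqref{eq:steady} in $H^1$. It nevertheless follows the linear asymptotics forever.
\item For $\sigma<\frac34$ the lower bound of Theorem \ref{thm:inflation} becomes large at $T\approx\epsilon^{-2/(3-4\sigma)}$, which matches Theorem \ref{thm:long}. In particular, Gevrey $\frac32$ regularity ($\sigma=\frac23$) does not give global stability of the linearized problem around general traveling waves.
\item Theorem \ref{thm:inflation} is a linear statement. We do not prove nonlinear instability for $\sigma<\frac34$, and we do not decide global stability for $\sigma=\frac34$.
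\end{itemize}

The proof does not use a weight adapted to echo chains. We use the coordinates of \cite{BM15} and treat one frequency level $N$ at a time. Up to very small errors, the part of the solution at this level solves the equations linearized around the solution itself, provided one passes to Alinhac's good unknown \cite{Ali89}. We write these equations for the Lagrangian displacement, as in \cite{FR60}. The growing vorticity then disappears from the coefficients, and only the decaying stream function and pressure remain. They are absorbed by a resolvent estimate that starts from Howard's substitution \cite{How61}. For low frequencies we use a variant of the symmetric unknowns of \cite{BCD22,BBCD23}. In the dissipative problem, a different change of unknowns that suppresses echoes was found by Knobel \cite{Kno25}.

The article is organized in the following way.
\begin{itemize}
\item Section \ref{sec:hom} contains the resolvent estimate, the coordinates and the bootstrap.
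\item In Section \ref{sec:high} we control high frequencies. This is the core of the proof.
\item In Section \ref{sec:low} we control low frequencies and prove Theorems \ref{thm:global} and \ref{thm:long}.
\item In Section \ref{sec:opt} we prove Theorem \ref{thm:inflation}.
\end{itemize}

\subsection*{Notation}
We write $\|\cdot\|$ for the $L^2$ norm, $\nabla^\perp=(-\p_y,\p_x)$, $\omega=\nabla^\perp\cdot u$, $\{f,g\}=\nabla^\perp f\cdot\nabla g$, and $D_t$ for the material derivative along $u$.

Theorems \ref{thm:global} and \ref{thm:long} are proved together, with $s_0=\frac34$ for the former. We fix
\begin{align*}
s_0<s_1<s<s_2<\sigma\quad\text{with}\quad\kappa:=s_1-s_0\le\tfrac1{100},
\end{align*}
a number $0<\eta<1$ with $2\eta\le s\eta^s$, and $\beta=(1-s)\eta^s\le\frac12$. We then choose, in this order, a small radius $\lambda$, a large constant $C_0$, a large time $T_0$ and a small number $\delta$. We put $\bar\lambda=(1+\frac\beta4)\lambda$. Unless stated otherwise, constants $c,C,C_j$ may depend on $(U,\Theta)$, on the exponents and on $\lambda$, but not on $C_0,T_0,\delta$, the time or the frequency level.

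\section{The Homogeneous Problem and Coordinates}
\label{sec:hom}

\subsection{A Resolvent Estimate}
We begin with the Taylor--Goldstein equation, written for the displacement.

\begin{lemma}
\label{lem:TG}
Let $h>0$ and $n$ be real functions of $r\in\R$ and $J=1/h$. Suppose that $h,J,n,h',n'$ are bounded by $K$ and that $nJ^2\ge\frac14+\frac1K$. Let $\gamma>0$, $\varpi=r-i\gamma$, and let
\begin{align}
\label{eq:TG}
(h\varpi^2\phi')'-J\varpi^2\phi+Jn\phi=\varpi F_1+(\varpi F_2)'+F_3,
\end{align}
where $d:=|\varpi\phi'|+|\varpi\phi|+|\phi|\in L^2$. Then $\|d\|\le C(K)\log(2+\frac1\gamma)\|F\|$.
\end{lemma}

\begin{proof}
We first multiply \eqref{eq:TG} by $(\overline\varpi/\varpi)\overline\phi$ and integrate. Since $|(\overline\varpi/\varpi)'|\le2/|\varpi|$, this gives $\|d\|^2\le C\|\phi\|^2+C\|F\|^2$. As $|\phi|\le d/|\varpi|$, there is $r_0=r_0(K)$ such that
\begin{align}
\label{eq:garding}
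\|d\|^2\le C\int_{|\varpi|\le r_0}|\phi|^2+C\|F\|^2 .
\end{align}
We may therefore assume $\gamma\le r_0$.

Next let $H=\varpi^{1/2}\phi$. The left-hand side of \eqref{eq:TG} equals
\begin{align*}
\varpi^{1/2}\Big[(h\varpi H')'-\tfrac12h'H-J\varpi H+\big(Jn-\tfrac h4\big)\frac H\varpi\Big].
\end{align*}
We multiply by $\varpi^{-1/2}\overline H=(\overline\varpi/\varpi)^{1/2}\overline\phi$, integrate and take the imaginary part. This yields
\begin{align*}
\gamma\int h|H'|^2+J|H|^2+\big(Jn-\tfrac h4\big)\frac{|H|^2}{|\varpi|^2}\le C\|F\|\|d\|.
\end{align*}
The integrand is comparable to $d^2/|\varpi|$, and hence
\begin{align}
\label{eq:layer}
\int_{-\gamma}^\gamma d^2\le C\|F\|\|d\|.
\end{align}

It remains to transport this bound out of the critical layer. On $[-r_0,r_0]$ the vector $\mathbf y=(\phi,h\varpi\phi'-F_2)$ solves
\begin{align*}
\varpi\mathbf y'=A_0\mathbf y+O(|\varpi||\mathbf y|+|F|),\qquad
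A_0=\begin{pmatrix}0&J(0)\\-J(0)n(0)&-1\end{pmatrix}.
\end{align*}
The eigenvalues of $A_0$ are $-\frac12\pm i(nJ^2(0)-\frac14)^{1/2}$, and $\arg\varpi$ is bounded. Thus $\mathbf x=\varpi^{-A_0}\mathbf y$ satisfies $|\mathbf x|\approx|\varpi|^{1/2}|\mathbf y|$ and $|\mathbf x'|\le C|\mathbf x|+C|\varpi|^{-1/2}|F|$. Let $L=\int_{-r_0}^{r_0}|\varpi|^{-1}\approx\log(2+\frac1\gamma)$. We apply Gronwall's lemma and average over the starting point in $[-\gamma,\gamma]$. By \eqref{eq:layer},
\begin{align*}
\sup_{|r|\le r_0}|\varpi||\mathbf y|^2\le C\int_{-\gamma}^\gamma|\mathbf y|^2+CL\|F\|^2\le C\|F\|\|d\|+CL\|F\|^2 .
\end{align*}
Hence $\int_{-r_0}^{r_0}|\phi|^2\le CL\|F\|\|d\|+CL^2\|F\|^2$, and \eqref{eq:garding} concludes the proof.
\end{proof}

For functions of $(t,z,v)\in\R\times\T\times\R$ we write $\p_v^t=\p_v-t\p_z$.

\begin{proposition}
\label{prop:res}
Let $h(v),J(v),n(v)$ be as in Lemma \ref{lem:TG}. Let $\chi\in C^1([T,T_1];H^2)$ with $\chi(T)=0$, and put $X=(\p_z\chi,\p_v^t\chi)$. Suppose that, after extension of all functions by zero to $t<T$,
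\begin{align}
\label{eq:L}
\p_z(J\dt^2X_1+JnX_1)+\p_v^t(h\dt^2X_2)=\p_z(\dt f_1+f_3)+\p_v^t\dt f_2
\end{align}
holds in distributions for $t<T_1$. Then for every $\gamma>0$, with norms in $L^2([T,T_1]\times\T\times\R)$,
\begin{align*}
\|e^{-\gamma t}\dt X\|+\|e^{-\gamma t}X_1\|\le C(K)\log(2+\tfrac1\gamma)\|e^{-\gamma t}f\|.
\end{align*}
\end{proposition}

\begin{proof}
For the $z$-average the equation says $h\dt X_2=f_2$. For a mode $k\ne0$ we pass to the variable $x=z+tv$, in which $\dt$ becomes $\dt+ikv$ and $\p_v^t$ becomes $\p_v$. We take the Laplace transform in time at $\gamma+i\tau$. As a function of $r=kv+\tau$, $\phi=k\hat\chi$ then solves \eqref{eq:TG} with $F=(\hat f_1,-i\hat f_2,-i\hat f_3)$, and $d\approx|\widehat{\dt X}|+|\hat X_1|$. Since $|k|\ge1$, Lemma \ref{lem:TG} applies uniformly in $k$ and $\tau$.

The bilinear form of \eqref{eq:TG} is symmetric, so the a priori estimate also gives unique solvability. By Plancherel's theorem the operator in \eqref{eq:L} has an inverse on the whole time axis which obeys the claimed bound. This inverse is holomorphic and polynomially bounded in the Laplace variable on the half plane with real part at least $\gamma$. By the Paley--Wiener theorem it is causal. If we extend $\chi$ past $T_1$ with compact support in time, it therefore agrees for $t<T_1$ with the solution generated by $f1_{t<T_1}$.
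\end{proof}

\subsection{Coordinates and the Bootstrap}
We use the following standard local theory.

\begin{lemma}
\label{lem:local}
Let $F=(u-(U,0),\theta-\Theta)$ and $F(t_0)\in\G^{\sigma,\lambda_0}$. The solution can be continued, and stays locally bounded in $\G^\sigma$, as long as $F$ is bounded in $H^4$. For every $T_0$ there are $\lambda_1,C(T_0)>0$ such that small data lead to a solution with $\|F(t)\|_{\G^{\sigma,\lambda_1}}\le C(T_0)\|F(t_0)\|_{\G^{\sigma,\lambda_0}}$ for $|t-t_0|\le T_0$.
\end{lemma}

\begin{proof}
This is the energy method of \cite{LO97,KV09}. Let $A=(1-\Delta)^2\exp(\mu(t)(1-\Delta)^{\sigma/2})$ with $\mu$ small. The pressure drops out of the energy, the commutator with $U\p_x$ involves only $U'$, and the other linear terms are bounded. The usual commutator estimate gives
\begin{align*}
\tfrac{d}{dt}\|AF\|^2\le C(1+\|F\|_{H^4})\|AF\|^2+\big(2\dot\mu+C\mu(1+\|AF\|)\big)\|(1-\Delta)^{\sigma/4}AF\|^2.
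\end{align*}
The choice $\dot\mu=-C\mu(1+\|AF\|)$ proves both claims. The argument backward in time is the same.
\end{proof}

Following \cite{BM15}, for $t\ge T_0$ we set
\begin{align*}
v(t,y)=\frac1t\Big(T_0U(y)+\int_{T_0}^t\av{u^x}(\tau,y)d\tau\Big),\qquad z=x-tv .
\end{align*}
We write $y=Y(t,v)$, $J=\p_vY$ and $h=1/J$. From now on all quantities are functions of $(t,z,v)$. Norms, Fourier multipliers, $\dt$ and $\p=(\p_z,\p_v)$ refer to these variables. The symbols $\nabla$, $\Delta$, $\{\cdot,\cdot\}$ and $D_t$ keep their Eulerian meaning, so that $\p_x=\p_z$ and $\p_y=h\p_v^t$.

A superscript $\circ$ denotes the value of a quantity for the stationary solution. For example, $Y^\circ=U^{-1}$ and $\theta^\circ=\Theta\circ U^{-1}$. Gevrey changes of variables preserve $\G^\sigma$ up to a loss in the radius. In particular $h^\circ-1$, $J^\circ-1$ and $\p_v\theta^\circ-\alpha$ belong to $\G^\sigma$.

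We decompose
\begin{align*}
u=(v+\bar u,0)+\nabla^\perp\psi,\qquad\theta=\theta^\circ+\bar\theta+\theta_{\neq},
\end{align*}
where $\bar u,\bar\theta$ do not depend on $z$ and $\av\psi=0$. We further put
\begin{align*}
\Omega=\omega_{\neq}=\Delta\psi,\qquad n=\p_y\av\theta,\qquad R=nJ^2 .
\end{align*}
The Eulerian time derivative of $v$ is $\bar u/t$, and $\{f,g\}=h(\p_zf\p_vg-\p_vf\p_zg)$. Hence
\begin{align*}
D_t=\dt+b\cdot\p,\qquad b=(-h\p_v\psi,\ h\p_z\psi+\bar u/t),
\end{align*}
and \eqref{eq:B} implies
\begin{align}
\label{eq:system}
\begin{split}
\dt Y&=-J\bar u/t,\\
\dt(t\bar u)&=-\bar u\p_v\bar u-th\p_v\av{u^x_{\neq}\p_z\psi},\\
\dt\bar\theta&=-t^{-1}\bar u\p_v(\theta^\circ+\bar\theta)-h\p_v\av{\theta_{\neq}\p_z\psi},\\
\dt\Omega&=\p_z\theta-(b\cdot\p\Omega)_{\neq}+h\p_z\psi\,\p_v(h+h\p_v\bar u),\\
\dt\theta_{\neq}&=-n\p_z\psi-(b\cdot\p\theta_{\neq})_{\neq}.
\end{split}
\end{align}

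We work with the norms
\begin{align*}
\|f\|_{\mu,j}=\|(1+|\kk|)^je^{\mu|\kk|^s}\hat f\|,\qquad\|f\|_\mu=\|f\|_{\mu,0}.
\end{align*}
For $\frac\lambda2\le\mu\le\bar\lambda$ they satisfy $\|fg\|_\mu\le C\|f\|_\mu\|g\|_\mu$, because
\begin{align}
\label{eq:concave}
|\kk_1+\kk_2|^s\le|\kk_1|^s+s|\kk_2|^s\quad\text{if }|\kk_2|\le|\kk_1|.
\end{align}
Moreover $|e^{\mu|\kk_1+\kk_2|^s-\mu|\kk_1|^s}-1|\le\mu|\kk_2|^se^{\mu|\kk_2|^s}$ and $\sigma>s$. Thus for $a^\circ\in\{h^\circ,J^\circ,R^\circ\}$ and $\mu\le1$
\begin{align}
\label{eq:smallcomm}
\|[e^{\mu|\kk|^s},a^\circ]f\|\le C_*\mu\|f\|_\mu,
\end{align}
with $C_*$ independent of $\mu$. This is the reason for choosing $\lambda$ small.

At the time $T_0$, where $J=J^\circ$, we assume
\begin{align}
\label{eq:data}
\big\|\big(\bar\theta,\ T_0\bar u,\ T_0^{3/2}\psi,\ T_0^{1/2}\theta_{\neq}\big)(T_0)\big\|_{\G^{s_2,1}}\le\delta/C_0 .
\end{align}
The bootstrap assumption is
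\begin{align}
\label{eq:boot}
\|J-J^\circ\|_{\bar\lambda}+\|\bar\theta\|_{\bar\lambda,1}+t^{\frac34}\|\bar u\|_{\bar\lambda}+t^{\frac32-\kappa}\|\p_z^2\psi\|_{\bar\lambda}+t^{\frac12-\kappa}\|\p_z\theta\|_{\bar\lambda}\le\delta
\end{align}
on an interval $[T_0,T_*]$ with
\begin{align}
\label{eq:time}
\delta\,T_*^{3/2-2s_0}\le1 .
\end{align}
For $s_0=\frac34$ the last condition is no restriction.

\begin{proposition}
\label{prop:boot}
If a solution as in Lemma \ref{lem:local} satisfies \eqref{eq:data}, \eqref{eq:boot} and \eqref{eq:time}, then \eqref{eq:boot} holds on $[T_0,T_*]$ with $\delta/2$ in place of $\delta$.
\end{proposition}

Until the end of its proof in Section \ref{sec:low} we assume these three hypotheses. By a Neumann series, $\|h-h^\circ\|_{\bar\lambda}\le C\delta$.

\begin{lemma}
\label{lem:elliptic}
Let $M$ be a positive Fourier multiplier such that $[M,h]M^{-1}$ and $[M,J]M^{-1}$ have sufficiently small norm on $L^2$. If $\Delta q=\di F$ and $M\nabla q\in L^2$, then $\|M\nabla q\|\le C\|MF\|$.
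\end{lemma}

\begin{proof}
The equation reads $\p_z(J\p_zq)+\p_v^t(h\p_v^tq)=\p_z(JF^x)+\p_v^tF^y$. We apply $M$, test with $Mq$ and absorb the commutators.
\end{proof}

\begin{lemma}
\label{lem:coeff}
For every $j$, in the norm $\|\cdot\|_{\lambda,j}$,
\begin{align*}
h-h^\circ,\ J-J^\circ,\ n-n^\circ&=O(\delta),&\dt h,\ \dt J,\ \dt n&=O(\delta t^{-7/4}),\\
\psi,\ b,\ p_{\neq}&=O(\delta t^{-3/2+\kappa}),&\nabla u-(\nabla u)^\circ,\ \nabla\theta-(\nabla\theta)^\circ&=O(\delta t^{1/2+\kappa}).
\end{align*}
\end{lemma}

\begin{proof}
Since $\lambda<\bar\lambda$, everything except the pressure bound follows from \eqref{eq:boot} and \eqref{eq:system}. We have $\Delta p_{\neq}=\di F$ with
\begin{align*}
F=\theta_{\neq}e_2-2\p_y\av{u^x}u^ye_1-\{\psi,u_{\neq}\}_{\neq}.
\end{align*}
Let $\mu=(\lambda+\bar\lambda)/2$. By \eqref{eq:smallcomm}, Lemma \ref{lem:elliptic} applies to $M=e^{\mu|\kk|^s}$. It yields
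\begin{align*}
\|p_{\neq}\|_\mu+\|\p_v^tp_{\neq}\|_\mu\le C\|F\|_\mu\le C\delta t^{-1/2+\kappa}.
\end{align*}
The identity $t\p_zp_{\neq}=\p_vp_{\neq}-\p_v^tp_{\neq}$ gains the remaining factor $t^{-1}$ in the norms $\|\cdot\|_{\lambda,j}$.
\end{proof}

\section{High Frequencies and Gevrey Regularity}
\label{sec:high}

In this section we show that high frequencies are much smaller than \eqref{eq:boot} requires.

\begin{proposition}
\label{prop:tail}
Let $f\in\{J-J^\circ,\bar u,\bar\theta,\psi,\theta_{\neq}\}$. For $T_0\le t\le T_*$ and $N\ge t^{1/100}$,
\begin{align*}
\|1_{|\kk|\ge N}\hat f(t)\|\le\delta\exp\big(-(1+\tfrac\beta2)\lambda N^s\big).
\end{align*}
\end{proposition}

\subsection{A Heuristic for the Gevrey Class}
This subsection is not used in the proofs. At time $t$ the low frequency part of the solution consists of layers of thickness $t^{-1}$ that move with relative velocity $\epsilon t^{-1/2}$. A perturbation of frequency $N$ in $v$ is resonant if its horizontal frequency is $k\approx N/t$. The layers amplify it by the Kelvin--Helmholtz instability at the rate $k\epsilon t^{-1/2}$, but never faster than their vorticity $\epsilon t^{1/2}$. The total growth should thus be the exponential of
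\begin{align*}
\int_0^\infty\epsilon\min(t^{1/2},Nt^{-3/2})\,dt\approx\epsilon N^{3/4}.
\end{align*}
The two rates agree at $t=\sqrt N$, which separates the two regimes below.

\subsection{Linearization and Good Unknowns}
For $K\ge1$ we use the bounded, time-independent weights
\begin{align*}
m_K(\kk)=\exp\big(\lambda K^{s-1}\min(|\kk|,K)\big).
\end{align*}
They satisfy $m_K(\kk)\le e^{\lambda|\kk|^s}$ and $m_K(\kk_1+\kk_2)\le m_K(\kk_1)m_K(\kk_2)$, and $\log m_K$ has Lipschitz constant $\lambda K^{s-1}$.

\begin{lemma}
\label{lem:weights}
Uniformly in $K\ge1$,
\begin{align}
\|m_K(af)\|&\le C\|a\|_{\lambda,2}\|m_Kf\|,\notag\\
\|[m_K,a]f\|&\le CK^{s-1}\|a\|_{\lambda,3}\|m_Kf\|,\label{eq:comm}\\
\tfrac d{dt}\|m_Kf\|&\le C\delta K^st^{-5/4}\|m_Kf\|+\|m_KD_tf\|.\label{eq:transport}
\end{align}
The last estimate also holds with $\dt+t^{-1}\bar u\p_v$ in place of $D_t$.
\end{lemma}

\begin{proof}
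We have $|m_K(\kk_1+\kk_2)-m_K(\kk_1)|\le CK^{s-1}|\kk_2|e^{\lambda|\kk_2|^s}m_K(\kk_1)$. The first two estimates follow from Young's inequality. The difference on the left vanishes unless $|\kk_1|\le K+|\kk_2|$. Hence $\|[m_K,b\cdot\p]f\|\le CK^s\|b\|_{\lambda,4}\|m_Kf\|$. The $L^2$ energy estimate for $m_Kf$ and Lemma \ref{lem:coeff} give \eqref{eq:transport}.
\end{proof}

We now fix $N\ge T_0^{1/100}$, which is large, and consider times
\begin{align*}
T_0\le t\le T_N:=\min(T_*,N^{100}).
\end{align*}
Powers of $t$ are thus bounded by powers of $N$. We write $m=m_N$, and $P$ for the projection onto $|\kk|>\eta N$.

\begin{defi}
A quantity $f=f^\circ+\tilde f$ is \emph{admissible} if $f^\circ$ is a constant plus a fixed function in $\G^\sigma$, and $\|\tilde f\|_{\lambda,j}\le C_j\delta N^{C_j}$ for all $j$. Its high frequency part is $f^+=P\tilde f$. A function $r$ is \emph{negligible}, written $r\equiv0$, if for all $j$
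\begin{align*}
\|m\p^jr\|\le C_j\delta N^{C_j}e^{-\beta\lambda N^s}.
\end{align*}
We write $\ee$ for any bound of the form $C\delta N^Ce^{-\beta\lambda N^s}$.
\end{defi}

Both classes are stable under $\p$ and under multiplication by admissible quantities. By Lemma \ref{lem:coeff} and the equations, $h,J,\psi,\bar u,b,p_{\neq},\nabla u,\nabla\theta$ are admissible, and so are $\dt h,\dt J,\dt\psi,\dt\bar u$. The unbounded quantities $Y,u^x,\theta$ differ from $Y^\circ,v,\theta^\circ$ by admissible functions. We define $f^+=P(f-f^\circ)$ for them as well.

The next lemma says that $f\mapsto f^+$ is a derivation up to negligible terms.

\begin{lemma}
\label{lem:leibniz}
For admissible $f,g$,
\begin{align*}
f^+g^+\equiv0,\qquad(fg)^+\equiv f^+g+fg^+,\qquad P(fg^+)\equiv fg^+ .
\end{align*}
\end{lemma}

\begin{proof}
The bilinear operators $(F,G)\mapsto PF\,PG$ and $(F,G)\mapsto P(FG)-(PF)G-F\,PG$ have bounded symbols. We claim that on their supports
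\begin{align}
\label{eq:gain}
\log m(\kk_1+\kk_2)\le\lambda|\kk_1|^s+\lambda|\kk_2|^s-\beta\lambda N^s .
\end{align}
If $|\kk_1|,|\kk_2|>\eta N$, this follows from \eqref{eq:concave}. Otherwise, say, $|\kk_2|\le\eta N$, and exactly one of $|\kk_1|$, $|\kk_1+\kk_2|$ exceeds $\eta N$. Then $|\kk_1|^s+|\kk_2|^s\ge(\eta N)^s$ and $|\kk_1+\kk_2|\le2\eta N$. So $\log m\le2\eta\lambda N^s\le s\lambda(\eta N)^s$, and \eqref{eq:gain} holds again.

By Young's inequality these operators give negligible output on the pairs $(\tilde f,\tilde g)$, $(f^\circ,\tilde g)$ and $(\tilde f,g^\circ)$. Constants in $f^\circ,g^\circ$ do not contribute. Since $\sigma>s$, the products $(Pf^\circ)\tilde g$ and $\tilde fPg^\circ$ are negligible too. This proves the first two claims. The third follows by applying them to $f$ and $g^+$.
\end{proof}

The coordinate $Y$ has a high frequency part of its own. We remove its effect by passing to the good unknown
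\begin{align*}
f^\sharp=f^+-Y^+\p_yf .
\end{align*}

\begin{lemma}
\label{lem:linear}
Let $\vartheta=\theta^\sharp$. There is an admissible $\varphi$ with $\varphi^\circ=0$ such that $w=\nabla^\perp\varphi$ satisfies $w\equiv u^\sharp$ and, for some $q$ with $\nabla q\in L^2$,
\begin{align}
D_tw+w\cdot\nabla u+\nabla q&\equiv\vartheta e_2,\qquad D_t\vartheta+w\cdot\nabla\theta\equiv0,\label{eq:lin}\\
(\dt+t^{-1}\bar u\p_v)Y^+&\equiv-t^{-1}\big((1+\p_v\bar u)Y^++J\av{w^x}\big).\label{eq:Yplus}
\end{align}
At time $T_0$ the functions $w,\vartheta$ are negligible and $Y^+=0$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:leibniz} throughout. From $hJ=1$ we get $h^+\equiv-h^2\p_vY^+=-h\p_yY^+$. Therefore $(\p_yf)^+\equiv\p_yf^+-\p_yY^+\p_yf$, that is,
\begin{align*}
(\nabla f)^\sharp\equiv\nabla f^\sharp .
\end{align*}
The identities $D_tx=u^x$ and $D_ty=u^y$ read $v+b_1+tb_2=u^x$ and $\dt Y+Jb_2=u^y$. They imply
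\begin{align*}
b_1^++tb_2^+=(u^x)^+,\qquad Jb_2^+\equiv(u^y)^+-D_tY^+ .
\end{align*}
Since $\p_vf=J\p_yf+t\p_xf$, we obtain for $f\in\{u^x,u^y,\theta\}$
\begin{align*}
(D_tf)^+\equiv D_tf^++b^+\cdot\p f\equiv D_tf^++u^+\cdot\nabla f-(D_tY^+)\p_yf .
\end{align*}
We subtract $Y^+\p_yD_tf=Y^+(D_t\p_yf+\p_yu\cdot\nabla f)$ and find
\begin{align*}
(D_tf)^\sharp\equiv D_tf^\sharp+u^\sharp\cdot\nabla f .
\end{align*}
We apply this to $D_t\theta=0$ and to
\begin{align*}
D_tu+\nabla p_{\neq}=\big(\theta_{\neq}+\p_y\av{(u^y)^2}\big)e_2 .
\end{align*}
Any multiple of $e_2$ that is independent of $z$ is a gradient. We thus obtain \eqref{eq:lin} with $u^\sharp$ in place of $w$.

Now define
\begin{align*}
\varphi=\psi^\sharp-\p_v^{-1}P\big(J\bar u^+-(1+\p_v\bar u)Y^+\big).
\end{align*}
Then $w^y=(u^y)^\sharp$ and $w^x\equiv-(\p_y\psi)^\sharp+\bar u^+-Y^+\p_y(v+\bar u)=(u^x)^\sharp$. The difference $w-u^\sharp$ is a sum of admissible multiples of the bilinear expressions of Lemma \ref{lem:leibniz}. All their arguments and coefficients are built from $h,J,\psi,\bar u,Y^+$, whose time derivatives are admissible. By the product rule, $\dt(w-u^\sharp)\equiv0$ as well. This proves \eqref{eq:lin}.

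Equation \eqref{eq:Yplus} follows from $\dt Y=-J\bar u/t$ and $\bar u^+\equiv\av{w^x}+hY^+(1+\p_v\bar u)$. The statement at $T_0$ follows from \eqref{eq:data}, since $s_2>s$.
\end{proof}

It remains to show that the linear system \eqref{eq:lin} amplifies
\begin{align*}
E(t)=\|mw(t)\|+\|m\vartheta(t)\|
\end{align*}
by much less than $e^{\beta\lambda N^s}$.

\subsection{The Small Time Regime}

\begin{lemma}
\label{lem:small}
On $[T_0,T_N]$,
\begin{align}
\label{eq:crude}
\dot E\le C\delta N^st^{-5/4}E+C(1+\delta t^{1/2+\kappa})E+\ee .
\end{align}
In particular, $E(t)\le\exp(CN^{s_1}+C\delta N^s)\ee$ for $T_0\le t\le\min(T_N,\sqrt N)$.
\end{lemma}

\begin{proof}
As $u$ and $w$ are divergence-free, $\di D_tw=\di(w\cdot\nabla u)$. Hence $\Delta q=\di(\vartheta e_2-2w\cdot\nabla u+r)$ with $r\equiv0$. By \eqref{eq:comm}, Lemma \ref{lem:elliptic} applies to $M=m$. Together with Lemma \ref{lem:coeff} it shows
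\begin{align*}
\|mD_tw\|+\|mD_t\vartheta\|\le C(1+\delta t^{1/2+\kappa})E+\ee .
\end{align*}
Now \eqref{eq:crude} follows from \eqref{eq:transport}. For $t\le\sqrt N$, \eqref{eq:time} gives $t+\delta t^{3/2+\kappa}\le2t^{2s_0+\kappa}\le2N^{s_1}$, and we conclude by Gronwall's lemma.
\end{proof}

\subsection{The Long Time Regime}

\begin{lemma}
\label{lem:long}
Let $\max(T_0,\sqrt N)\le T<T_1\le\min(2T,T_N)$. Then
\begin{align*}
\sup_{[T,T_1]}E\le\exp\big(CN^{s_1}+C\delta N^sT^{-1/4}\big)(E(T)+\ee).
\end{align*}
\end{lemma}

\begin{proof}
We write $\mathcal D$ for any bound of the form $CN^C\exp(C\delta N^sT^{-1/4})(E(T)+\ee)$.

\emph{Step 1: The displacement.} Let $\chi$ solve $D_t\chi=\varphi$ with $\chi(T)=0$. Put
\begin{align*}
X=(\p_z\chi,\p_v^t\chi),\qquad\zeta=\nabla^\perp\chi=(-hX_2,X_1),\qquad\Sigma=\vartheta+\zeta\cdot\nabla\theta .
\end{align*}
Then $D_t\zeta-\zeta\cdot\nabla u=w$, and hence $D_t(\zeta\cdot\nabla f)=w\cdot\nabla f+\zeta\cdot\nabla D_tf$ for any $f$. We take $f=\theta$ and $f=u$, and use $D_tu=\theta e_2-\nabla p$. The system \eqref{eq:lin} becomes
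\begin{align}
\label{eq:disp}
D_t\Sigma\equiv0,\qquad D_t^2\zeta+(\nabla^2p)\zeta+\nabla q=\Sigma e_2+r,\qquad r\equiv0 .
\end{align}
By \eqref{eq:transport}, $\|m\Sigma\|\le\mathcal D$. Since $\di\zeta=0$,
\begin{align}
\label{eq:hessian}
(\nabla^2p)\zeta=\p_y^2\av p\,\zeta^ye_2+\nabla(\zeta\cdot\nabla p_{\neq})+\big(\{p_{\neq},\zeta^y\},-\{p_{\neq},\zeta^x\}\big).
\end{align}
Here $\p_y^2\av p=n-\p_y^2\av{(u^y)^2}$. The last term of \eqref{eq:hessian} involves only the derivatives $\p p_{\neq}$, which decay, and not the large derivative $\p_y^2p_{\neq}$.

\emph{Step 2: The small operators.} Estimate \eqref{eq:transport} gives $\|m_K\chi\|\le C\delta N^Ce^{C\delta K^s}$ for every $K\ge1$. As $m_K=e^{\lambda K^s}$ on $|\kk|\ge K$, it follows that
\begin{align}
\label{eq:half}
\|F\|_{\lambda/2,j}\le C_j\delta N^{C_j}\quad\text{for all }j
\end{align}
holds for $F=\chi$. It then also holds for $\dt\chi=\varphi-b\cdot\p\chi$, $X$, $\zeta$ and $D_t\zeta$. Since $9^s/2\ge1+\beta$, the part of any such $F$ with $|\kk|>9N$ is negligible. Thus $\|m\p F\|\le CN\|mF\|+\ee$.

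We set
\begin{align*}
\gamma=N^{s_1}/T .
\end{align*}
By \eqref{eq:time} and $T\ge\sqrt N$,
\begin{align*}
\delta NT^{-3/2+\kappa}\gamma^{-1}\le N^{1-s_1}T^{2s_0-2+\kappa}\le N^{-\kappa/2}.
\end{align*}
Let $\mathcal K$ be one of the operators $b\cdot\p$, $\{p_{\neq},\cdot\}$, or multiplication by $\dt h$ or $\dt J$. By Lemma \ref{lem:coeff}, for $F$ as in \eqref{eq:half},
\begin{align}
\label{eq:K}
\tn{\mathcal KF}\le CN^{-\kappa/2}\gamma\tn F+\ee,\qquad
\tn F:=\|e^{-\gamma(t-T)}mF\|_{L^2([T,T_1]\times\T\times\R)}.
\end{align}
The operator $\mathcal I=\int_T^t$ satisfies $\tn{\mathcal IF}\le\gamma^{-1}\tn F$. We will estimate
\begin{align*}
\mathcal E=\tn{\dt X}+\tn{X_1},
\end{align*}
which is finite and controls $\gamma\tn X$.

\emph{Step 3: Reduction to the homogeneous problem.} Let $W_1=D_tX_1$ and $W_2=D_t(hX_2)$, so that $W(T)=(w^y,-w^x)(T)$. By \eqref{eq:K},
\begin{align}
\label{eq:W}
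\tn{W_1-\dt X_1}+\tn{W_2-h\dt X_2}\le CN^{-\kappa/2}\mathcal E+\ee .
\end{align}
For a vector field $F$ we have $J\nabla^\perp\cdot F=\p_z(JF^y)-\p_v^tF^x$. Taking the curl of \eqref{eq:disp} and using \eqref{eq:hessian}, we obtain
\begin{align*}
\p_z(\dt A_1+A_3)+\p_v^t\dt A_2=0,
\end{align*}
where
\begin{align*}
A_1&=JW_1-(JW_1)(T)+\mathcal I\big(Jb\cdot\p W_1-W_1\dt J\big),\\
A_2&=W_2-W_2(T)+\mathcal I\big(b\cdot\p W_2-\{p_{\neq},X_1\}+r^x\big),\\
A_3&=J\big(\p_y^2\av pX_1-\{p_{\neq},\zeta^x\}-\Sigma-r^y\big).
\end{align*}
Since $A_1,A_2$ vanish at $T$, the equation remains valid after extension by zero to $t<T$. Let $h_T,J_T,n_T$ be the coefficients at time $T$. For small $\delta$ they satisfy the assumptions of Lemma \ref{lem:TG} with a fixed $K$. The function $m\chi$ solves \eqref{eq:L} with these coefficients and with
\begin{align*}
f_1=J_T\dt mX_1-mA_1,\quad f_2=h_T\dt mX_2-mA_2,\quad f_3=J_Tn_TmX_1-mA_3 .
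\end{align*}
We list the contributions to $\|e^{-\gamma(t-T)}f\|$.
\begin{itemize}
\item The values at $T$ and the terms with $\Sigma$ and $r$ contribute $\mathcal D$.
\item The remaining terms under $\mathcal I$, the term $\{p_{\neq},\zeta^x\}$ and the replacement of $W$ by $(\dt X_1,h\dt X_2)$ contribute $CN^{-\kappa/2}\mathcal E+\ee$. This follows from \eqref{eq:K}, \eqref{eq:W} and $\gamma\tn X\le\mathcal E$.
\item Replacing $J,h,J\p_y^2\av p$ by $J_T,h_T,J_Tn_T$ costs $CT^{-3/4}\mathcal E\le CN^{-3/8}\mathcal E$, by Lemma \ref{lem:coeff}.
\item Commuting these three coefficients with $m$ costs $CN^{s-1}\mathcal E$, by \eqref{eq:comm}.
\end{itemize}
As $\gamma^{-1}\le N^{100}$, Proposition \ref{prop:res} gives $\mathcal E\le C\log N\,(N^{-c}\mathcal E+\mathcal D)$. For large $N$ we conclude that $\mathcal E\le\mathcal D$.

\emph{Step 4: Return to $E$.} From $w=D_t\zeta-\zeta\cdot\nabla u$ and $\vartheta=\Sigma-\zeta\cdot\nabla\theta$ we get $\tn w+\tn\vartheta\le\mathcal D$. Hence $\int_T^{T_1}E\,dt\le e^{N^{s_1}}\mathcal D$. We insert this bound for the second term on the right of \eqref{eq:crude} and apply Gronwall's lemma to the first. Powers of $N$ are absorbed by $e^{N^{s_1}}$.
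\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
We apply Lemma \ref{lem:small}, and then Lemma \ref{lem:long} on at most $C\log N$ dyadic intervals. The factors $T^{-1/4}$ are summable. Thus on $[T_0,T_N]$
\begin{align*}
E\le\exp\big(CN^{s_1}\log N+C\delta N^s\big)\ee .
\end{align*}
By \eqref{eq:Yplus} and \eqref{eq:transport},
\begin{align*}
\tfrac d{dt}\|mY^+\|\le C(\delta N^st^{-5/4}+t^{-1})\|mY^+\|+CE+\ee,
\end{align*}
so $\|mY^+\|$ obeys a bound of the same form. The same is then true for $u^+\equiv w+Y^+\p_yu$, for $\theta^+=\vartheta+Y^+\p_y\theta$ and, as in Step 2 above, for $J^+=\p_vY^+$. Since $s_1<s$, all these bounds are at most $\delta e^{-\beta\lambda N^s/2}$ if $T_0$ is large and $\delta$ is small. Finally $\av{u^x}^+=\bar u^+$, $(u^y)^+=\p_z\psi^+$ and $m=e^{\lambda N^s}$ on $|\kk|\ge N$.
\end{proof}

\section{Low Frequencies and Asymptotic Behavior}
\label{sec:low}

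\begin{proof}[Proof of Proposition \ref{prop:boot}]
Recall that $\bar\lambda=(1+\frac\beta4)\lambda$. Summing Proposition \ref{prop:tail} over frequency shells, we obtain for each of the functions $f$ listed there
\begin{align*}
\|f\|_{\bar\lambda,j}\le C_j\big(t^{j/100}\|f\|_{\bar\lambda}+\delta t^{-10}\big).
\end{align*}
Thus each derivative costs at most a factor $t^{1/100}$, even in the top norm. The same holds for $h$, since $\p_vh=-h^2\p_vJ$. In this proof $O(\cdot)$ refers to $\|\cdot\|_{\bar\lambda}$. No term below carries more than four derivatives, and $\kappa\le\frac1{100}$.

The first three equations of \eqref{eq:system} give
\begin{align}
\label{eq:zero}
\dt J,\ \dt\bar\theta,\ \dt\p_v\bar\theta=O(\delta t^{-3/2}),\qquad\dt(t\bar u)=O(\delta^2t^{-9/10}).
\end{align}
Hence the first three terms of \eqref{eq:boot} are at most $C\delta(C_0^{-1}+T_0^{-1/2}+\delta)$.

Expanding $\Omega=\p_z^2\psi+(h\p_v^t)^2\psi$ and using the last two equations of \eqref{eq:system}, we find
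\begin{align}
\label{eq:expand}
\begin{split}
\Omega&=t^2h^2\p_z^2\psi+O(\delta t^{-2/5}),\\
\dt\Omega&=\p_z\theta+O(\delta t^{-9/10}),\\
\dt\p_z\theta&=-t^{-2}R\,\Omega+O(\delta t^{-19/10}).
\end{split}
\end{align}
The unknowns $Z=t^{-1/2}\Omega$ and $Q=t^{1/2}\p_z\theta-\frac12Z$ therefore satisfy
\begin{align}
\label{eq:ZQ}
t\dt Z=Q+O(\delta t^{-1/4}),\qquad t\dt Q=-(R-\tfrac14)Z+O(\delta t^{-1/4}).
\end{align}
Let $A=e^{\bar\lambda|\kk|^s}$ and $\mathcal N^2=\|AQ\|^2+\|(R^\circ-\frac14)^{1/2}AZ\|^2$. In the time derivative of $\mathcal N^2$ the main terms cancel. What remains are the errors in \eqref{eq:ZQ}, the commutator $[A,R^\circ]$, and $R-R^\circ=O(\delta)$. By \eqref{eq:smallcomm}, for small $\lambda$ and then small $\delta$,
\begin{align*}
t\dot{\mathcal N}\le\kappa\mathcal N+C\delta t^{-1/4},\qquad\text{so that}\qquad\mathcal N\le C\delta t^\kappa\big(C_0^{-1}+T_0^{-1/4}\big).
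\end{align*}
By the first line of \eqref{eq:expand}, the last two terms of \eqref{eq:boot} are at most $C\delta(C_0^{-1}+T_0^{-1/4})$. The claim follows for $C_0$ and $T_0$ large and $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:global} and \ref{thm:long}]
By Lemma \ref{lem:local} and $s_2<\sigma$, the solution exists on $[0,T_0]$ and satisfies \eqref{eq:data} with $\delta=C(T_0)C_0\epsilon$. The same lemma shows that the left-hand side of \eqref{eq:boot} is continuous in time. At $T_0$ it is less than $\delta$. As long as \eqref{eq:boot} holds, $v(t,\cdot)$ is a diffeomorphism and the perturbation is bounded in $H^4$ on finite time intervals. Proposition \ref{prop:boot} thus shows that the solution exists and satisfies \eqref{eq:boot} for all times allowed by \eqref{eq:time}. These are the time intervals stated in the theorems.

By \eqref{eq:zero}, $\|\dt R\|_{L^\infty}\le C\delta t^{-3/2}$. Hence \eqref{eq:ZQ} gives
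\begin{align*}
\|Q\|^2+\|(R-\tfrac14)^{1/2}Z\|^2\le C\delta^2,
\end{align*}
without the loss $t^\kappa$. By \eqref{eq:expand}, $\|\p_z^2\psi\|\le C\delta t^{-3/2}$ and $\|\p_z\theta\|\le C\delta t^{-1/2}$. Also $\|\p_v\psi\|\le C\delta t^{-1}$ by \eqref{eq:boot}. This proves the first two lines of \eqref{eq:damping}. The Eulerian time derivatives of $\av{u^x}$ and $\av\theta$ are $-\p_y\av{u^x_{\neq}u^y}$ and $-\p_y\av{\theta_{\neq}u^y}$. They are of size $\delta^2t^{-2+2\kappa}$ in $H^2$. This proves the third line, and \eqref{eq:mean} in the global case.

Now let $s_0=\frac34$. Since $v=\av{u^x}-\bar u$, the function $R(t,v(t,y))$ converges uniformly to $\nu(y)^2+\frac14$ at the rate $\delta t^{-3/4}$. Let $\mathcal Z(t,z,y)=(Z-iQ/\nu(y))(t,z,v(t,y))$. By \eqref{eq:ZQ} and the bound on $\bar u/t$,
\begin{align*}
\|t\dt\mathcal Z-i\nu\mathcal Z\|\le C\delta t^{-1/4}.
\end{align*}
So $t^{-i\nu}\mathcal Z$ converges in $L^2$ at the rate $C\delta t^{-1/4}$. We have $Z=\re\mathcal Z$, and $tv-\Phi$ does not depend on time. This proves \eqref{eq:scatter}.

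Finally, the same estimate gives $\|\Omega_\infty\|\ge c\|Z(T_0)\|-C\delta T_0^{-1/4}$. Fix $0\neq\psi_*\in\G^\sigma$ with $\av{\psi_*}=0$ and norm $1$ in $\G^{s_2,1}$. At time $T_0$ prescribe $\psi=\delta C_0^{-1}T_0^{-3/2}\psi_*$ and $\bar u=\bar\theta=\theta_{\neq}=0$. Then $\|Z(T_0)\|\ge c\delta/C_0$, so $\Omega_\infty\neq0$ if $T_0$ is large. Solving backward with Lemma \ref{lem:local} gives initial data that tend to zero with $\delta$ in a fixed space $\G^{\sigma,\lambda_1}$.
\end{proof}

\section{On the Optimality of the Exponent}
\label{sec:opt}

In this section we prove Theorem \ref{thm:inflation}. It does not depend on the previous sections, and we reuse some letters.

In the coordinates $(z,y)=(x-ty,y)$ the wave \eqref{eq:wave} does not depend on $y$. The linearized equations therefore preserve the frequency $\xi>0$ in $y$. We set
\begin{align*}
a&=\frac\xi{1+t^2},\qquad\ell=ta,\qquad D=\dt+iafV,\\
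\Delta_t&=\p_z^2+(i\xi-t\p_z)^2=(1+t^2)\big((\p_z-i\ell)^2-a^2\big),\\
\mathcal J_1&=i\xi fV'',\qquad\mathcal J_2=i\xi gV'-\alpha\p_z .
\end{align*}
For the vorticity $\Omega(t,z)$ and the temperature $\vartheta(t,z)$ the equations read
\begin{align}
\label{eq:wavelin}
D\Omega=\mathcal J_1\Delta_t^{-1}\Omega+\p_z\vartheta,\qquad D\vartheta=\mathcal J_2\Delta_t^{-1}\Omega .
\end{align}
The first one is $\dt\Omega=f\mathcal R_{a,\ell}\Omega+\p_z\vartheta$, with the Rayleigh operator
\begin{align*}
\mathcal R_{a,\ell}=-ia\Big(V-V''\big((\p_z-i\ell)^2-a^2\big)^{-1}\Big).
\end{align*}
The parameter $\ell$ changes at a rate of order one. We thus need an instability that is uniform in $\ell$, and obtain it from a thin jet.

\begin{lemma}
\label{lem:cone}
There exist trigonometric polynomials $V$ (real, with mean zero) and $\chi_0$, numbers $L\ge2$ and $\gamma_1,\eta_1>0$, and Hermitian forms $\mathcal B_\ell$ on $L^2(\T)$ such that $\mathcal B_\ell$ and $\p_\ell\mathcal B_\ell$ are uniformly bounded and
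\begin{align}
\label{eq:cone}
2\re\mathcal B_\ell(\mathcal R_{a,\ell}\Omega,\Omega)\ge2\gamma_1\mathcal B_\ell(\Omega,\Omega)+\|\Omega\|^2\qquad\text{for }|a-L|\le\eta_1,\ \ell\in\R .
\end{align}
Moreover, for $\ell\in\Z$ the value of $\mathcal B_\ell$ at $e^{i\ell z}V''\chi_0$ is a positive constant.
\end{lemma}

\begin{proof}
Let $V_0$ be supported in $(-2,2)$ with $0\le V_0\le1$, and let $c$ lie in the upper half plane. The equation
\begin{align*}
((V_0-c)^2\chi')'=(V_0-c)^2\chi
\end{align*}
has a solution $\chi_*\neq0$ that decays at $\pm\infty$ precisely if a Wronskian vanishes. Writing the equation as a system for $(\chi,(V_0-c)^2\chi')$, we see that this Wronskian is holomorphic in $c$, nonzero for large $|c|$, and continuous with respect to $V_0\in L^1$. For $V_0=1_{[-1,1]}$ it vanishes at the non-real roots of $c^2+(1-c)^2\tanh1=0$. By Hurwitz's theorem it has a zero $c$ for some smooth $V_0$. Then $V_0''\chi_*$ is an eigenfunction of
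\begin{align*}
\mathcal R=-i\big(V_0-V_0''(\p_r^2-1)^{-1}\big)
\end{align*}
on $L^2(\R)$, and the eigenvalue $-ic$ has positive real part.

As $\mathcal R$ is a compact perturbation of a skew-adjoint operator, its spectrum in the right half plane is discrete. Choose $0<\gamma_0<\re(-ic)$ such that the line with real part $\gamma_0$ avoids the spectrum. Let $\Pi_\pm$ be the spectral projections to the right and left of this line, and define
\begin{align*}
\mathcal B(F,F)=\int_0^\infty\|e^{-\tau(\mathcal R-\gamma_0)}\Pi_+F\|^2-\|e^{\tau(\mathcal R-\gamma_0)}\Pi_-F\|^2\,d\tau .
\end{align*}
Then $2\re\mathcal B((\mathcal R-\gamma_0)F,F)=\|\Pi_+F\|^2+\|\Pi_-F\|^2\ge\frac12\|F\|^2$, and $\mathcal B$ is positive at $V_0''\chi_*$.

Let $V(z)=V_0(Lz)$ on $(-\pi,\pi)$, and let $\mathcal B_\ell$ be the pullback of $\mathcal B$ by the isometry
\begin{align*}
\Gamma_\ell\Omega(r)=L^{-1/2}e^{-i\ell r/L}\Omega(r/L)1_{|r|<\pi L}.
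\end{align*}
The periodic operator $((\p_z-i\ell)^2-L^2)^{-1}$ has the kernel
\begin{align*}
-\frac1{2L}\sum_{j\in\Z}e^{i\ell(z-z'+2\pi j)}e^{-L|z-z'+2\pi j|}.
\end{align*}
On the support of $V$ the terms $j\ne0$ are exponentially small. Hence
\begin{align*}
\Gamma_\ell\mathcal R_{L,\ell}=L(\mathcal R+O(e^{-L}))\Gamma_\ell,
\end{align*}
uniformly in $\ell$. For large $L$ this gives \eqref{eq:cone} at $a=L$, with $\gamma_1=L\gamma_0$ and $2\|\Omega\|^2$ in place of $\|\Omega\|^2$. Subtracting the mean of $V$ does not change the left-hand side. By continuity we may now vary $a$ slightly, approximate $V$ in $C^2$ by a trigonometric polynomial, and approximate $\chi_*(Lz)$ in $L^2$ by a trigonometric polynomial $\chi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inflation}]
\emph{Step 1: Growth on a time window.} The pair $t^{-1/2}f$, $t^{1/2}g-\frac12t^{-1/2}f$ solves a system like \eqref{eq:ZQ} with $R=\alpha t^2/(1+t^2)$ and no error terms. Hence $|f|+(1+t)|g|\le C\epsilon(1+t)^{1/2}$ and
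\begin{align*}
f=\epsilon t^{1/2}\Big(c_0\cos\big((\alpha-\tfrac14)^{1/2}\log t+c_0'\big)+o(1)\Big),\qquad c_0\ne0 .
\end{align*}
We can thus choose $T_1\in[T,CT]$, $T_2=(1+c)T_1$ and $\xi\approx T^2$ such that $\ell(T_1)\in\Z$ and, on $[T_1,T_2]$,
\begin{align*}
|a-L|\le\min(\eta_1,1),\qquad f\approx\mathcal A:=\epsilon T^{1/2}.
\end{align*}
By assumption $\mathcal A$ is large. Let $\Lambda=(\xi-\p_z^2)^{1/2}$. For $t\le T_2$ the symbol of $-\Delta_t$ is at least $\max(k^2,\xi)$, so $\Lambda^2\Delta_t^{-1}$ is bounded. On $[T_1,T_2]$ we have $|\dot\ell|\le C$ and
\begin{align*}
\tfrac d{dt}\|\Lambda\vartheta\|\le C\|\Lambda\vartheta\|+C\mathcal A\|\Omega\|.
\end{align*}
By \eqref{eq:cone}, $\mathcal Q=\mathcal B_{\ell(t)}(\Omega,\Omega)-\mathcal A^{-1}\|\Lambda\vartheta\|^2$ satisfies
\begin{align}
\label{eq:Qgrow}
\begin{split}
\dot{\mathcal Q}-2\gamma_1f\mathcal Q&\ge(f-C)\|\Omega\|^2+(2\gamma_1f-C)\mathcal A^{-1}\|\Lambda\vartheta\|^2\\
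&\quad-C\|\Omega\|\|\Lambda\vartheta\|\ \ge\ 0 .
\end{split}
\end{align}

\emph{Step 2: The dual system.} To connect this growth to the time $t=0$, let $(\chi,\varrho)$ solve
\begin{align*}
D\chi=\Delta_t^{-1}(\mathcal J_1\chi+\mathcal J_2\varrho),\qquad D\varrho=\p_z\chi,
\end{align*}
with $\chi(T_1)=e^{i\ell z}\chi_0/(i\xi f)$ and $\varrho(T_1)=0$. This system has two properties.
\begin{itemize}
\item Since $[D,\mathcal J_2]=0$ and $[D,\mathcal J_1]=[\p_z,\mathcal J_2]$, the pair $\Omega=\mathcal J_1\chi+\mathcal J_2\varrho$, $\vartheta=\mathcal J_2\chi$ solves \eqref{eq:wavelin}.
\item Since $\mathcal J_1,\mathcal J_2$ are skew-adjoint, the pairing $(\chi,\Omega_*)_{L^2}+(\varrho,\vartheta_*)_{L^2}$ is constant in time for every solution $(\Omega_*,\vartheta_*)$ of \eqref{eq:wavelin}.
\end{itemize}
At $T_1$ we have $\Omega=e^{i\ell z}V''\chi_0$ and $\|\Lambda\vartheta\|\le C$. So $\mathcal Q(T_1)\ge c$, and \eqref{eq:Qgrow} gives
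\begin{align}
\label{eq:growth}
\|\Omega(T_2)\|\ge c\exp(2c_1\epsilon T^{3/2})
\end{align}
for some $c_1>0$.

Let $\rho=\xi^{-1/4}$ and $\mathcal Y=\|e^{\rho|k|}\Lambda\chi\|+\|e^{\rho|k|}\varrho\|$. The term $iafV$ is skew-adjoint, and its commutator with the weights gains a factor $\rho$. Therefore
\begin{align*}
|\dot{\mathcal Y}|\le C\big(\rho a|f|+|f|+\xi^{1/2}|g|+1\big)\mathcal Y\quad\text{on }[0,T_1],
\end{align*}
and $\mathcal Y(0)\le\exp(C\xi^{3/4})$. For a large constant $K$, the part of $(\chi,\varrho)(0)$ with $|k|>K\xi$ thus has norm at most $1$ with respect to the weight $\exp(2|\kk|^{3/4})$. Let $(\chi_1,\varrho_1)$ be the remaining part and let $B$ be its $L^2$ norm.

\emph{Step 3: Conclusion.} If $B\le\exp(c_1\epsilon T^{3/2})$, then $(\Omega,\vartheta)(0)$ has Gevrey norm at most $\exp(CT^{2\sigma}+c_1\epsilon T^{3/2})$. By \eqref{eq:growth} this solution has the claimed amplification at time $T_2$.

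Otherwise, let $(\Omega_*,\vartheta_*)$ be the solution with data $(\chi_1,\varrho_1)/B$. Their Gevrey norm is at most $\exp(CT^{2\sigma})$. The conserved pairing gives
\begin{align*}
\exp(c_1\epsilon T^{3/2})\le B=(\chi(T_1),\Omega_*(T_1))_{L^2}\le C\|\Omega_*(T_1)\|,
\end{align*}
so this solution has the claimed amplification at time $T_1$.

In both cases the initial velocity is controlled by the initial vorticity, since $\xi\ge1$. Solutions of \eqref{eq:wavelin} depend continuously on $\xi$. We superpose them over a short interval of frequencies and take the real part. After normalization this gives the solution on $\T\times\R$ claimed in the theorem.
\end{proof}

\begin{thebibliography}{BBCD23}

\bibitem[Ali89]{Ali89}
S.~Alinhac. Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Comm. Partial Differential Equations} 14 (1989).

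\bibitem[BBCD23]{BBCD23}
J.~Bedrossian, R.~Bianchini, M.~Coti Zelati, M.~Dolce. Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations. \emph{Comm. Pure Appl. Math.} 76 (2023). arXiv:2103.13713.

\bibitem[BCD22]{BCD22}
R.~Bianchini, M.~Coti Zelati, M.~Dolce. Linear inviscid damping for shear flows near Couette in the 2D stably stratified regime. \emph{Indiana Univ. Math. J.} 71 (2022).

\bibitem[BM15]{BM15}
J.~Bedrossian, N.~Masmoudi. Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem[CN25]{CN25}
M.~Coti Zelati, M.~Nualart. Limiting absorption principles and linear inviscid damping in the Euler--Boussinesq system in the periodic channel. \emph{Comm. Math. Phys.} 406 (2025).

\bibitem[EN25]{EN25}
A.~Enciso, M.~Nualart. Linear inviscid damping for stably stratified Boussinesq flows. arXiv:2510.27278.

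\bibitem[FR60]{FR60}
E.~Frieman, M.~Rotenberg. On hydromagnetic stability of stationary equilibria. \emph{Rev. Mod. Phys.} 32 (1960).

\bibitem[Har75]{Har75}
R.~J.~Hartman. Wave propagation in a stratified shear flow. \emph{J. Fluid Mech.} 71 (1975).

\bibitem[How61]{How61}
L.~N.~Howard. Note on a paper of John W. Miles. \emph{J. Fluid Mech.} 10 (1961).

\bibitem[IJ23]{IJ23}
A.~D.~Ionescu, H.~Jia. Non-linear inviscid damping near monotonic shear flows. \emph{Acta Math.} 230 (2023).

\bibitem[JW24]{JW24}
C.~Jurja, K.~Widmayer. Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation. arXiv:2408.15154.

\bibitem[Kno25]{Kno25}
N.~Knobel. Suppression of fluid echoes and Sobolev stability threshold for 2D dissipative fluid equations around Couette flow. arXiv:2505.23391.

\bibitem[KV09]{KV09}
I.~Kukavica, V.~Vicol. On the radius of analyticity of solutions to the three-dimensional Euler equations. \emph{Proc. Amer. Math. Soc.} 137 (2009).

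\bibitem[LO97]{LO97}
C.~D.~Levermore, M.~Oliver. Analyticity of solutions for a generalized Euler equation. \emph{J. Differential Equations} 133 (1997).

\bibitem[Mil61]{Mil61}
J.~W.~Miles. On the stability of heterogeneous shear flows. \emph{J. Fluid Mech.} 10 (1961).

\bibitem[MSZ22]{MSZ22}
N.~Masmoudi, B.~Said-Houari, W.~Zhao. Stability of the Couette flow for a 2D Boussinesq system without thermal diffusivity. \emph{Arch. Ration. Mech. Anal.} 245 (2022).

\bibitem[MZ24]{MZ24}
N.~Masmoudi, W.~Zhao. Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. \emph{Ann. of Math.} 199 (2024).

\bibitem[YL18]{YL18}
J.~Yang, Z.~Lin. Linear inviscid damping for Couette flow in stratified fluid. \emph{J. Math. Fluid Mech.} 20 (2018).

\bibitem[Zil22]{Zil22}
C.~Zillinger. On stability estimates for the inviscid Boussinesq equations. arXiv:2209.01950.

\end{thebibliography}
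\end{document}
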